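\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\lra}{\longrightarrow}
\newcommand{\co}{\colon}
\newcommand{\smin}{\smallsetminus}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sM}{\mathcal M}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\TOP}{\textup{TOP}}
\newcommand{\Diff}{\textup{Diff}}
\newcommand{\emb}{\textup{emb}}
\newcommand{\nat}{\textup{nat}}
\newcommand{\intr}{\textup{int}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}
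\DeclareMathOperator{\hofib}{hofib}

\begin{document}

\title[Convergence for $B\TOP(V)$]{Functor calculus and the convergence of the Taylor tower of $B\TOP(V)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Orthogonal calculus approximates $B\TOP(m)$ by a tower whose layers are infinite loop spaces. We prove that this tower converges for $m\ge 10$: the map to the $k$-th stage is $((k+1)m-8k)$-connected. We also prove convergence for the concordance spaces of all compact smooth manifolds of dimension at least $10$. The proof rests on parametrized surgery beyond the middle dimension, which cuts the cobordism category of manifolds with boundary down to manifolds with $3$-dimensional spines.
\end{abstract}
\maketitle

\section{Introduction}
Orthogonal calculus \cite{WeissOrth} studies a continuous functor $F$, from finite dimensional inner product spaces to based spaces, by means of a tower of polynomial approximations $F\to T_kF$. The bottom stage is $F(\RR^\infty)$, and the homotopy fiber of $T_kF(V)\to T_{k-1}F(V)$ is
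\[ \Omega^\infty\big((S^{kV}\wedge\Theta^{(k)}F)_{hO(k)}\big) \]
for a spectrum $\Theta^{(k)}F$, the $k$-th derivative. The main example in geometric topology is $Bt(V)=B\TOP(V)$, where $\TOP(V)$ is the homeomorphism group of $V$. Its bottom stage is understood through surgery, and its first derivative is Waldhausen's $A(*)$ \cite{Wald}.

Reis and Weiss developed their calculus version of the discriminant method \cite{RWdisc} as part of an attack on the second derivative, by way of smooth maps to the plane. In \cite[\S3]{RWpont} they point out a more basic problem: unlike the tower of $BO(V)$ \cite{Arone}, the tower of $Bt$ is not known to converge. Without convergence, the higher derivatives need not describe $\TOP(m)$ for any $m$. We solve this problem in dimensions $\ge10$.

\begin{thm}\label{thm-top}
Let $m\ge10$ and $k\ge0$. The map $B\TOP(m)\to T_kBt(\RR^m)$ is $((k+1)m-8k)$-connected, and $\pi_i\Theta^{(k+1)}Bt=0$ for $i<-8k$. In particular
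\[ B\TOP(m)\simeq\holim_k\,T_kBt(\RR^m). \]
The same statements hold for the functor $V\mapsto\TOP(V)/O(V)$.
\end{thm}

By Morlet's equivalence $B\Diff_\partial(D^m)\simeq\Omega^m_0(\TOP(m)/O(m))$, every homotopy group of the diffeomorphism group of $D^m$ is therefore computed by an explicit finite stage of the tower.

The case $k=0$ is classical \cite{KS}. For $k=1$, Igusa's stability theorem \cite{Igusa} gives a connectivity of about $4m/3$. Krannich and Randal-Williams \cite{KRW} determined the second derivative rationally, and showed that the map to the second stage is rationally about $5m/2$-connected. Rational convergence is discussed in \cite{RWicm} as a possible explanation for the band pattern in the rational homotopy of $B\Diff_\partial(D^m)$. Theorem~\ref{thm-top} is integral and covers all $k$. The constant $8$ is probably not optimal, though by \cite{KRW} it cannot be replaced by a number less than $2$. We prove nothing about $m\le9$.

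\medskip
Theorem~\ref{thm-top} is deduced, by smoothing theory, from a statement about the smooth concordance group $C(M)$ of a compact manifold $M$. In section~\ref{sec-thick} we define a functor $C_M$ with $C_M(V)\simeq C(M\times D(V))$ whose structure maps are the usual stabilization maps.

\begin{thm}\label{thm-conc}
Let $M$ be any compact smooth manifold of dimension $m\ge10$. Then $BC(M)\to T_{k-1}BC_M(0)$ is $(k(m-8)+1)$-connected for every $k\ge1$.
\end{thm}

For $k=1$ this is a stability statement, which we have not tried to optimize. The point is that one constant works for all $k$. The geometric input is the next theorem. It concerns the cobordism category $\sC$ of $d$-manifolds with boundary, with a tangential structure (section~\ref{sec-surg}).

\begin{thm}\label{thm-cob}
Let $\sC^{3,3}\subset\sC$ consist of the objects which are built from handles of index $\le3$, and the morphisms which are built from their source by attaching handles of index $\le3$. If $d\ge11$, then $B\sC^{3,3}\to B\sC$ is a weak equivalence.
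\end{thm}

Here is how theorem~\ref{thm-conc} follows. Thickening by the disc of $V$ makes $\sC$ into a functor of $V$. By a theorem of Genauer, $B\sC$ does not depend on $V$, and so neither does $B\sC^{3,3}$. A morphism space of $\sC^{3,3}$ differs from $BC(T)$, for a suitable $T$, only by bundle data and spaces of embeddings of $3$-dimensional handlebodies. The towers of these converge at the required rate. Hence the first homotopy group violating the estimate is the same for morphism spaces as for concordance spaces. We show that this group cannot cancel in the classifying space. Since the classifying space is constant, the group is zero.

\medskip
The idea of isolating diffeomorphism groups by comparing a cobordism category with embedding spaces is due to Weiss \cite{WeissDalian}. It was developed in \cite{Kupers,KRW} and has a precursor in \cite{Wald}. Surgery on objects and morphisms is modeled on Galatius and Randal-Williams \cite{GRW} and on Botvinnik and Perlmutter \cite{BP}. In those papers the surgery data are made disjoint by general position, which stops at the middle dimension. We go further by using the multiple disjunction theorems of Goodwillie and of Goodwillie and Klein. As in \cite{RWdisc}, the convergence estimate is obtained from a geometric resolution at the level of homology.

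\medskip
A based space or spectrum is \emph{$a$-connective} if $\pi_i$ is trivial for $i<a$. We write $|V|$ for $\dim V$. Manifolds are smooth, and corners are rounded where convenient.

\section{Systems of discs}\label{sec-discs}
In this section $W$ is a compact manifold of dimension $\ell\ge10$, and $M\subset\partial W$ is a compact codimension zero submanifold. Let $\partial_1W$ be the closure of $\partial W\smin M$. We write $h(W,M)\le p$ if $W$ is obtained from a collar on $M$ by attaching handles of index $\le p$, and we write $h(W)$ for $h(W,\emptyset)$. By \cite{WallConn}, for $p\ge3$,
\begin{equation}\label{eqn-wall}
h(W,M)\le p\quad\Longleftrightarrow\quad(W,\partial_1W)\text{ is $(\ell-p-1)$-connected.}
\end{equation}

Fix $q$ with $4\le q\le\ell$. A \emph{disc} in $(W,M)$ is a neatly embedded $D^{\ell-q}$ with boundary in $\partial W\smin M$. A \emph{half-disc} is a neatly embedded $D^{\ell-q-1}\times[0,1]$ whose \emph{base} $D^{\ell-q-1}\times0$ is a disc in $M$, and whose remaining boundary lies in $\partial_1W$. Both have codimension $q$, and both come with a trivialized tubular neighborhood. A \emph{system} is a finite ordered set, possibly empty, of disjoint discs or of disjoint half-discs. \emph{Drilling} means removing the open tubular neighborhoods. Drilling a disc creates a new piece of boundary $S=S^{q-1}\times D^{\ell-q}$, with $h(S)\le q-1$.

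\begin{lem}\label{lem-drill}
\textup{(a)} Let $Q\subset\partial W\smin M$ be compact of codimension zero, with $h(Q)\le q-1$. Then $h(W,M)\le q$ implies $h(W,M\sqcup Q)\le q$, and $h(W,M\sqcup Q)\le q-1$ implies $h(W,M)\le q-1$.

\textup{(b)} Let $W'$ be obtained by drilling a disc. If $h(W,M)\le q-1$, then $h(W',M\sqcup S)\le q-1$ and $h(W',M)\le q-1$.

\textup{(c)} Let $(W',M')$ be obtained by drilling a half-disc. Then $h(W,M)\le q$ if and only if $h(W',M')\le q$.
\end{lem}

\proof In (a), the first claim follows from~(\ref{eqn-wall}), since $\partial_1W$ is obtained from $\partial_1W\smin Q$ by attaching cells of dimension $\ge\ell-q$. For the second, build a collar on $Q$ first.

Let $E$ be the disc or half-disc. Removing $E$ does not change the fundamental groupoid of $W$ or of $\partial_1W$. So by~(\ref{eqn-wall}) it suffices to compare homology with local coefficients. By excision, the homologies of $(W,\partial_1W)$ and $(W\smin E,\partial_1W\smin E)$ differ by that of $(D^q,S^{q-1})\times(E,E\cap\partial_1W)$. This is concentrated in degree $\ell$ for a disc, and is zero for a half-disc. That proves (c) and the first claim of (b). The second claim of (b) follows from (a). \qed

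\medskip
An $I$-cube $\sX$ is a contravariant functor on the subsets of a finite set $I$. It is \emph{$c$-cartesian} if $\sX(I)\to\holim_{J\ne I}\sX(J)$ is $c$-connected. Thus $0$-cartesian means that this map is onto on $\pi_0$.

\begin{thm}\label{thm-disj}\cite{Goo,GK}
Let $Q_1,\dots,Q_r$, where $r\ge1$, be disjoint compact neat submanifolds of codimension $q\ge3$ in a manifold $N$. Put $Q_J=\bigcup_{j\in J}Q_j$.
\begin{itemize}
\item[(i)] Let $K$ be a compact manifold with handles of index $\le p$ relative to a part of $\partial K$, and fix an embedding of that part in $\partial N$ away from the $Q_j$. The cube $J\mapsto\emb(K,N\smin Q_J)$ is $(1-p+r(q-2))$-cartesian.
\item[(ii)] The cube $J\mapsto CE(Q_J,N)$ of spaces of concordance embeddings is $r(q-2)$-cartesian.
\end{itemize}
\end{thm}

Part (i) is \cite[thm.~A]{GK}. Part (ii) is obtained from \cite[thm.~D]{Goo}, in the form given in \cite[\S2]{GKK}, by passing to fibers in one direction.

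Given a map of $I$-cubes $\sY\to\sX$ and $x\in\sX(J)$, the homotopy fibers over the images of $x$ form a $J$-cube, the \emph{fiber cube} at $x$. We use two rules.
\begin{itemize}
\item[(C1)] If $\sX$ and the fiber cubes at all $x\in\sX(I)$ are $0$-cartesian, then so is $\sY$.
\item[(C2)] If $\sY$ and the fiber cubes at all $x\in\sX(J)$, $J\ne I$, are $0$-cartesian, then so is $\sX$.
\end{itemize}
The first is in \cite[\S1]{Calc2}. For the second, lift a point of $\holim_{J\ne I}\sX(J)$ to $\holim_{J\ne I}\sY(J)$ by induction over $J$. All restriction maps between embedding spaces below are fibrations, by isotopy extension.

\begin{prop}\label{prop-cube}
Suppose that $h(W,M)\le q$ and $|I|\ge2$. Let $\sE(J)$ be the space of tuples $(E_j)_{j\in J}$ of pairwise disjoint systems, in either of the following senses.
\begin{itemize}
\item[(a)] Each $E_j$ is a system of half-discs with prescribed base $P_j$, where the $P_j\subset M$ are pairwise disjoint.
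\item[(b)] Each $E_j$ is a system of a prescribed number of discs.
\end{itemize}
Then the $I$-cube $\sE$ is $0$-cartesian.
\end{prop}

\proof Suppose first that $q\ge\ell-2$. Pick $i\in I$. It suffices to treat the cube of embeddings of $E_i$ in the complements of the other systems. Embed first $E_i\cap\partial_1W$, and then the rest of $E_i$. Each step gives a $0$-cartesian cube by theorem~\ref{thm-disj}(i) with $p\le2$, and (C1) applies. From now on $q\le\ell-3$.

(a) We use induction on the number of handles of $(W,M)$, ordered by index. If there are none, then $\sE(J)\simeq CE(P_J,M)$ and theorem~\ref{thm-disj}(ii) applies. Otherwise let $\sB$ be the space of embeddings $(D^p,S^{p-1})\times D^{\ell-p}\to(W,M)$ isotopic to the first handle. Let $\sB(J)\subset\sB$ consist of those whose attaching region misses $P_J$. Let $\sY(J)\subset\sE(J)\times\sB$ be the space of disjoint pairs.

The cube $J\mapsto\sB(J)$ is pulled back from $J\mapsto\emb(S^{p-1}\times D^{\ell-p},M\smin P_J)$. That cube is $(2-p+|I|(q-2))$-cartesian, hence $0$-cartesian. A fiber cube of $\sY(J)\to\sB(J)$ at a point of $\sB(I)$ is a cube of type (a) for the complement of the first handle, and so is $0$-cartesian by induction. By (C1), $\sY$ is $0$-cartesian.

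By (C2) it remains to examine the fiber cube of $\sY\to\sE$ at a point $(E_j)_{j\in J}$. It consists of the embeddings in $\sB$ which avoid some of the $E_j$. For $J=\emptyset$ it is the nonempty space $\sB$. For $J\ne\emptyset$, embed first the attaching region and then the rest of the handle. By theorem~\ref{thm-disj}(i) and (C1), the cube is $0$-cartesian provided $1-p+|J|(q-2)\ge0$. This leaves only the case $p=q$ and $J=\{j\}$.

In that case we must isotope a core $K\cong D^q$ off $E_j$, allowing $\partial K$ to move in $M$. We may assume that $K$ meets $E_j$ transversely in finitely many points. Join such a point to $\partial K$ by an arc in $K$, and to $P_j$ by an arc in $E_j$. All handles now have index $q$, so $(W,M)$ is $1$-connected. Hence the two arcs and an arc in $M$ bound a triangle. Since $K$ and $E_j$ have codimension $\ge3$, the triangle can be embedded so as to meet them only in the two arcs. There is no framing obstruction, because the triangle retracts to the union of these arcs. Pushing $K$ across it moves $\partial K$ through $P_j$ and removes the intersection point. This proves (a).

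(b) Cut each disc, with its tubular neighborhood, into two halves, and call one of them its \emph{foot}. The space of embeddings of a foot is equivalent to the frame bundle of $\partial_1W$. A point of $\holim_{J\ne I}\sE(J)$ selects a component of that frame bundle for each foot. So we may require throughout that each foot lie in a prescribed component.

Let $\sY(J)$ be the space of disjoint embeddings of the systems $E_j$ for $j\in J$ and of the feet of $E_j$ for $j\notin J$. It maps to the constant cube of embeddings of all feet. The fiber cubes are of type (a), for the complement of the feet, with their frontiers added to $M$; see lemma~\ref{lem-drill}(a). So $\sY$ is $0$-cartesian.

We pass from $\sY$ to $\sE$ by forgetting one foot at a time, and use (C2). Suppose that the foot belongs to $E_i$, and consider a fiber cube indexed by $J$. Its vertices are points at the subsets containing $i$. The other vertices form a $(J\smin i)$-cube $\Phi$ of components of frame bundles of open subsets of $\partial_1W$. These subsets are obtained by deleting disjoint pieces with spines of codimension $\ge q$. If $J\smin i=\emptyset$, then $\Phi$ is a connected space. Otherwise $\Phi$ is $(1+|J\smin i|(q-2))$-cartesian, by the higher Blakers--Massey theorem \cite[2.3]{Calc2}. In all cases $\Phi$ is $1$-cartesian, and so the fiber cube is $0$-cartesian. \qed

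\begin{cor}\label{cor-contr}
Suppose that $h(W,M)\le q$. Let $Z_0$ be a nonempty union of components of the space of systems of discs, and let $Z_s\subset Z_0^{s+1}$ consist of the pairwise disjoint tuples. Then the semi-simplicial space $Z_\bullet$ has weakly contractible realization. The same holds for systems of half-discs whose bases move freely in $P$, where $P$ is a union of components of $M$ with $h(P)\le q$.
\end{cor}

\proof Each $Z_s$ maps onto $\pi_0$ of its homotopy matching object. For discs this is proposition~\ref{prop-cube}(b). For half-discs, apply (C1) to the map which remembers the bases, using (b) for $P$ and (a) for $W$.

Replace $Z_\bullet$ by a Reedy fibrant semi-simplicial Kan complex. The matching maps are then Kan fibrations which are onto on $\pi_0$, hence surjective. So in each simplicial degree we have a semi-simplicial set $K$ in which every map $\partial\Delta^s\to K$, $s\ge0$, extends over $\Delta^s$. The identity of $K$ extends simplex by simplex over the cone on $K$. Hence $|K|$ is contractible, and so is $|Z_\bullet|$. \qed

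\section{Surgery beyond the middle dimension}\label{sec-surg}
Fix a vector bundle $\xi$ of rank $d\ge11$ on a finite complex $X$. An object of $\sC$ is a compact $(d-1)$-manifold $P$, neatly embedded in $[0,\infty)\times\RR^\infty$, with a bundle map $\RR\oplus TP\to\xi$. A morphism from $P$ to $Q$ is a compact $d$-manifold $W$ with corners, neatly embedded in $[0,t]\times[0,\infty)\times\RR^\infty$ for some $t>0$, with a bundle map $TW\to\xi$. It is required to be the cylinder on $P$ near time $0$ and the cylinder on $Q$ near time $t$. We call $\partial W\smin(P\sqcup Q)$ its \emph{free boundary}.

Let $\sC^{a,b}$ be the subcategory defined by $h(P)\le a$ and $h(W,P)\le b$. Then
\begin{equation}\label{eqn-chain}
\sC^{3,3}\subset\sC^{3,4}\subset\sC^{4,4}\subset\cdots\subset\sC^{d-1,d-1}\subset\sC^{d-1,d}=\sC.
\end{equation}
In these non-unital categories the source-target map is a fibration and cylinders are weak units. Therefore Quillen's theorem~A is available, and the object space may be replaced by any discrete set of objects meeting all its components, without changing the weak homotopy type of the classifying space \cite[\S\S4--5]{ERW}. Embeddings in euclidean space and collars are contractible choices, and we suppress them in this section.

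\begin{thm}\label{thm-gen}\cite{Genauer}
The Pontryagin--Thom construction gives a weak equivalence of loop spaces $\Omega B\sC\to\Omega^\infty\Sigma^\infty X_+$. On a bundle of morphisms $\emptyset\to\emptyset$ it is the Becker--Gottlieb transfer, followed by the map to $X$.
\end{thm}

For the description by the transfer see \cite{RS1,RS2}.

Call a system of discs of codimension $q$ in $W$ \emph{reducing} for $(W,P)$ if drilling it produces $W'$ with $h(W',P)\le q-1$. For example, if $h(W,P)\le q$, then the cocores of the $q$-handles form a reducing system.

\begin{prop}\label{prop-obj}
For $4\le q\le d-1$, the inclusion $B\sC^{q-1,q}\to B\sC^{q,q}$ is a weak equivalence.
\end{prop}

\proof Write $\sC'=\sC^{q-1,q}$ and fix an object $P$ of $\sC^{q,q}$. We must show that the comma category $P\downarrow\sC'$ has contractible classifying space. Let a point of $Z_{s,p}$ consist of a $p$-simplex $P\to Q_0\to\cdots\to Q_p$ of its nerve, with first arrow $W$, and $s+1$ pairwise disjoint systems of half-discs in $(W,P\sqcup Q_0)$. We require that the bases of each system form a reducing system for $(P,\emptyset)$. This defines a bi-semi-simplicial space.

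First forget the half-discs. By lemma~\ref{lem-drill}(a) we have $h(W,P\sqcup Q_0)\le q$. The cocores of the $q$-handles of $P$ extend vertically to half-discs, because the attaching spheres of $W$ have dimension $<q$ and can be moved off them. So corollary~\ref{cor-contr} applies to the fibers, and $|Z_{\bullet,\bullet}|\simeq B(P\downarrow\sC')$.

Next remember only the bases. This maps $Z_{\bullet,\bullet}$ to the semi-simplicial space of reducing systems in $P$, which is contractible by the same corollary. Fix an $s$-simplex of it, and let $P'$ be obtained by drilling all its discs. By lemma~\ref{lem-drill}(b), $P'$ is an object of $\sC'$. Drilling the half-discs identifies the fiber with the nerve of $P'\downarrow\sC'$, up to levelwise equivalence. Indeed, the condition on handles is respected by lemma~\ref{lem-drill}(c). An inverse is given by gluing back the cylinder on the drilled part of $P$, along a collar in the free boundary. As $P'$ belongs to $\sC'$, this fiber has contractible realization. Hence so has $Z_{\bullet,\bullet}$. \qed

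\begin{prop}\label{prop-mor}
For $4\le q\le d$, the inclusion $B\sC^{q-1,q-1}\to B\sC^{q-1,q}$ has a left inverse in the weak homotopy category.
\end{prop}

\proof Let a point of $Z_{s,p}$ consist of composable morphisms $W_j\co P_{j-1}\to P_j$ of $\sC^{q-1,q}$, for $1\le j\le p$, and pairwise disjoint systems of discs $E_{j,0},\dots,E_{j,s}$ in each $(W_j,P_{j-1}\sqcup P_j)$. We require each $E_{j,a}$ to be reducing for $(W_j,P_{j-1})$. When morphisms are composed, we take unions of systems. By lemma~\ref{lem-drill}(a), $h(W_j,P_{j-1}\sqcup P_j)\le q$, and the cocores of the $q$-handles of that pair are reducing for $(W_j,P_{j-1})$. Corollary~\ref{cor-contr}, applied to $\coprod W_j$, now shows that $Z=|Z_{\bullet,\bullet}|\to B\sC^{q-1,q}$ is a weak equivalence. The inclusion of $B\sC^{q-1,q-1}$ lifts to $Z$, using $s=0$ and empty systems.

To map $Z$ to $B\sC^{q-1,q-1}$ we use the standard construction of \cite[\S4]{GMTW}. Suppose given, continuously in $z\in Z$, a $d$-manifold $W_z$ with boundary, a bundle map to $\xi$, and a proper smooth $g_z\co W_z\to(0,1)$. Suppose also given an open set of \emph{allowed} pairs $(z,c)$, projecting onto $Z$, with $c$ a regular value of $g_z$ and of $g_z|\partial W_z$. The tuples $(z,c_0<\dots<c_r)$ of allowed values form a semi-simplicial space whose realization is weakly equivalent to $Z$. Cutting $W_z$ at the levels $c_i$ maps it to the nerve of $\sC$.

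Give a point $z$ of $Z_{s,p}\times\Delta^s\times\Delta^p$ the simplex coordinates
\[ w_0,\dots,w_s\in[0,1]\ \text{ with }\max_aw_a=1,\qquad 0=x_0\le x_1\le\dots\le x_p\le x_{p+1}=2. \]
Extend $W_1\cup\dots\cup W_p$ by cylinders $W_0$ and $W_{p+1}$ at the two ends. We may assume that the $P_j$ come with bicollars $P_j\times[0,1]$, disjoint from each other and from the tubular neighborhoods of the discs. Fix a smooth step function $\beta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with positive derivative in between. Let $g$ be $x_j$ on $W_j$ outside the bicollars, and $x_j+(x_{j+1}-x_j)\beta$ on the bicollar of $P_j$.

Now modify this near each disc of $E_{j,a}$. Let $r\in[0,3]$ be the radial coordinate of its tubular neighborhood, and put
\[ \lambda=w_a\cdot\min(1,2-x_j),\qquad\delta=6\min(\lambda,1-\lambda). \]
Subtract $\delta\,\beta(3-r)$ from $g$. If $\lambda\ge\frac12$, also delete the region $r<1$. Finally let $W_z=g^{-1}(0,1)$, and allow all values other than the numbers $x_j$ and $x_j-\delta$.

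The deletion causes no discontinuity, because $g<0$ on the region $r\le2$ when $\lambda$ is near $\frac12$. The construction also respects faces. A disc with $w_a=0$ has no effect. If $x_j=x_{j+1}$, the bicollar of $P_j$ has no effect. If $x_1=0$ then $g\le0$ on $W_1$, and if $x_p=2$ then $g=2$ on $W_p$, in both cases away from the inner bicollar.

An allowed level set is the disjoint union of some $P_j$ and copies of $S=S^{q-1}\times D^{d-q}$, so it is an object of $\sC^{q-1,q-1}$. The region between two allowed levels is a composite of morphisms, each of which is the disjoint union of a cylinder and one of the following pieces.
\begin{itemize}
\item A ball $D^q\times D^{d-q}$, as a morphism $\emptyset\to S$.
\item A product $S\times[1,2]$, as a morphism $\emptyset\to S$.
\item Some $W_j$ with $x_j<1$, in which the systems with $w_a>0$ have been drilled. The copies of $S$ with $w_a<1$ are added to the source, and those with $w_a=1$ are free boundary.
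\end{itemize}
The first two have handles of index $\le q-1$. So has the third, by lemma~\ref{lem-drill}(b), because one of the reducing systems has $w_a=1$. We therefore get a map $Z\to B\sC^{q-1,q-1}$.

On the lifted copy of $B\sC^{q-1,q-1}$ there are no discs, and we can deform this map by enlarging the interval $(0,1)$ to $(0,2)$. Cutting at the midpoints of the intervals $[x_j,x_{j+1}]$, with weights $(x_{j+1}-x_j)/2$, then returns the original point. So the map is a left inverse. \qed

\proof[Proof of theorem~\ref{thm-cob}] By~(\ref{eqn-chain}) and the two propositions, $B\sC^{3,3}\to B\sC$ is injective on homotopy groups. Both spaces are connected, since every object receives a morphism from $\emptyset$.

Let $\sD\simeq\coprod_r(X^r)_{h\Sigma_r}$ be the monoid of morphisms $\emptyset\to\emptyset$ which are parametrized as disjoint unions of unit discs of fibers of $\xi$. The transfer of a bundle of such unions is the transfer of the covering formed by the centers. So by theorem~\ref{thm-gen}, the loop map
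\begin{equation}\label{eqn-bpq}
\Omega B\sD\lra\Omega B\sC\lra\Omega^\infty\Sigma^\infty X_+
\end{equation}
restricts on $\sD$ to the Barratt--Priddy--Quillen map. That map is a group completion \cite{Segal}. Hence~(\ref{eqn-bpq}) is a homology equivalence of loop spaces, and therefore a weak equivalence. As $\sD\to\sC$ factors through $\sC^{3,3}$, surjectivity follows. \qed

\section{Thickening and orthogonal calculus}\label{sec-thick}
Let $U$ be a manifold with boundary, not necessarily compact. Choose a smooth $\rho\co U\to[0,\infty)$ which vanishes exactly on $\partial U$, to first order. The \emph{thickening} of $U$ by an inner product space $V$ is
\[ \sigma_VU=\{(x,v)\in U\times V~:~\|v\|^2\le\rho(x)\}, \]
with the function $\rho(x)-\|v\|^2$. An open embedding $\varphi\co U\to U'$ thickens to
\begin{equation}\label{eqn-thick}
\sigma_V\varphi(x,v)=(\varphi(x),u(x)v),\qquad u=(\rho'\circ\varphi/\rho)^{1/2}.
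\end{equation}
Here $u$ is smooth and positive, also on $\partial U$. This is functorial in $\varphi$; in particular the choice of $\rho$ is immaterial. Also $\sigma_V\varphi$ has the same function $u$ as $\varphi$, so that $\sigma_{V'}\sigma_V=\sigma_{V\oplus V'}$ on the nose. Therefore
\[ G_U(V)=\Diff_c(\sigma_VU), \]
the group of compactly supported diffeomorphisms, \emph{not} required to fix the boundary, is a continuous functor of $V$. It is natural for open embeddings of $U$.

For compact $M$ put $\hat M=\intr(M)\times[0,\infty)$ and $C_M=G_{\hat M}$. As $\sigma_V\hat M\cong\intr(M)\times V\times[0,\infty)$, we have $C_M(V)\simeq C(M\times D(V))$. The map $C_M(V)\to C_M(V\oplus\RR)$ spins a concordance through a half-turn about its free end, so it is the usual stabilization. By \cite{Igusa} it is $1$-connected if $\dim M\ge9$.

For a based functor $F$, let $F^{(k)}$ be its $k$-th unstable derivative (appendix~\ref{sec-an}), and put $R_kF=\hofib(F\to T_{k-1}F)$.

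\begin{defn}\label{defn-an}{\rm
Let $n\ge2$ and $b_k(V)=k(n+|V|)+1$. We call $F$ \emph{$n$-analytic to order $k$} if $F^{(j)}(V)$ is $b_j(V)$-connective for all $V$ and $1\le j\le k$. By lemma~\ref{lem-rem} it is equivalent to ask this of $R_jF(V)$. If this holds for all $k$, we call $F$ \emph{$n$-analytic}.}
\end{defn}

The following statement contains theorem~\ref{thm-conc}.

\begin{thm}\label{thm-concan}
If $M$ is compact of dimension $m\ge10$, then $BC_M$ is $(m-8)$-analytic.
\end{thm}

For the rest of this section put $d=m+1$ and $n=m-8=d-9$. Call a compact manifold $T$ \emph{thin} if $h(T)\le3$. By Wall's classification of stable thickenings \cite{WallThick}, thin manifolds of a given dimension $\ge7$ correspond bijectively to simple homotopy types of finite $3$-complexes with a stable vector bundle. In particular every thin $d$-manifold has the form $T\times[0,1]$ with $T$ thin.

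Let $\xi$ have rank $d$. Let $\sC_V$ be the category $\sC^{3,3}$ for the bundle $\xi\oplus V$, formed with $\RR^\infty\times V$ in place of $\RR^\infty$. We thicken objects and morphisms using the coordinate in $[0,\infty)$ as $\rho$, and we add $V$ to the bundle maps. This makes $\sC_V$ a continuous functor of $V$. Put
\[ Y_p(V)=\coprod_{P_0,\dots,P_p}\ \prod_{j=1}^p\sC_V(\sigma_VP_{j-1},\sigma_VP_j), \]
where the $P_j$ run through the \emph{set} of objects of $\sC_0$. This is a semi-simplicial functor, and $Y_0$ is constant.

\begin{lem}\label{lem-low}
The maps $Y_p(V)\to Y_p(V\oplus\RR)$ are $2$-connected, and the maps $|Y_\bullet(0)|\to|Y_\bullet(V)|$ are weak equivalences.
\end{lem}

\proof For the first claim we may take $p=1$ and, increasing $d$, also $V=0$. For a thin $m$-manifold $P$, let $\sM(P)$ be the moduli space of thin $d$-manifolds $W$ with an embedding $P\to\partial W$. Thickening by $\RR$ maps it to the corresponding space in dimension $d+1$. On the fibers of $\sM(P)\to\sM(\emptyset)$ this map is $2$-connected, by proposition~\ref{prop-emb}. On $\pi_0\sM(\emptyset)$ it is bijective, by Wall's classification.

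Consider the component of $W=T\times[0,1]$ in $\sM(\emptyset)$. Over it, consider the part of $\sM(T)$ where $T\to W$ is a simple homotopy equivalence. By the $s$-cobordism theorem this part is $BC(T)$, where thickening is $2$-connected by Igusa's theorem. The five lemma shows that thickening is $2$-connected on $\sM(\emptyset)$, and hence on every $\sM(P)$.

Now $\sC_0(P,Q)$ fibers over the part of $\sM(P\sqcup Q)$ where $h(W,P)\le3$. By~(\ref{eqn-wall}) and duality, this condition says that $H^4(W,P)$ vanishes for all local coefficients. So it holds for $W$ if and only if it holds for the thickening. The fibers are spaces of bundle maps $TW\to\xi$ prescribed on $P\sqcup Q$, and on these thickening is $(d-5)$-connected. This proves the first claim.

By Wall's classification again, the thickened objects meet all components of the object space of $\sC_V$. So $|Y_\bullet(V)|\simeq B\sC_V$. By theorem~\ref{thm-cob} and its proof, the composite $B\sD\to B\sC_0\to B\sC_V$ is a weak equivalence for every $V$, since thickened discs are discs. \qed

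\medskip
For a morphism $W\co P\to Q$ of $\sC_0$, put $W^\circ=W\smin(P\sqcup Q)$. Write $(Y_1,W)$ for $Y_1$ based at the thickenings of $W$. If $T$ is a thin $m$-manifold, an embedding $e\co T\to\partial W^\circ$ extends to a collar $\hat T\to W^\circ$, and so induces $e_*\co C_T\to G_{W^\circ}$. Up to homotopy this depends only on the isotopy class of $e$. Call $e$ a \emph{face} if $(W,e(T))\cong(T\times[0,1],T\times1)$. Faces exist, because $W$ is thin and $T\times1$ can be moved off $P\sqcup Q$ by general position.

\begin{lem}\label{lem-compare}
Let $e\co T\to\partial W^\circ$ be a face. For $k\ge1$ and $1\le i<b_k(V)$ there are isomorphisms
\[ \pi_iR_k(Y_1,W)(V)\xrightarrow{\ \partial\ }\pi_{i-1}R_kG_{W^\circ}(V)\xleftarrow{\ e_*\ }\pi_{i-1}R_kC_T(V). \]
Under $\partial$, a path in $Y_1(0)$ acts by the diffeomorphism which it determines. Composition of $W_1$ and $W_2$ corresponds to the sum of the maps induced by the inclusions $W_j^\circ\subset(W_1\cup W_2)^\circ$.
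\end{lem}

\proof Let $\tilde Y(V)$ be the space of morphisms $W'\in\sC_V(\sigma_VP,\sigma_VQ)$ with a diffeomorphism $\psi\co\sigma_VW\to W'$ which is standard near source and target. This is a principal $G_{W^\circ}(V)$-bundle over a union of components of $Y_1(V)$. It is functorial in $V$ by~(\ref{eqn-thick}), and compatible with composition. So it gives a boundary map $\partial$ with the stated properties.

Pull back the tangential structure along $\psi$, restrict to $W\subset\sigma_VW$, and divide by $u$ on the summand $V$. This is a natural weak equivalence from $\tilde Y(V)$ to the space of bundle maps $TW\oplus V\to\xi\oplus V$ prescribed on $P\sqcup Q$. That space fibers over a space of maps to $X$, which is independent of $V$. The fiber is a space of sections, over a pair of homotopy dimension $\le4$, with values in $GL(\RR^d\oplus V)$. By example~\ref{expl-O}, $\tilde Y^{(k)}(V)$ is $(k(d-1+|V|)-4)$-connective. So $\tilde Y$ is $n$-analytic and $\partial$ is an isomorphism.

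The composite $\hat T\to W^\circ\to W$ is isotopic to a diffeomorphism onto $W\smin T'$, where $T'\cong T$ is the closure of $\partial W\smin e(T)$. Apply proposition~\ref{prop-emb} to $T'$ and to $P\sqcup Q$. It shows that both $C_T\to G_W$ and $G_{W^\circ}\to G_W$ induce isomorphisms on $\pi_{i-1}R_k(-)(V)$. Hence so does $e_*$. \qed

\proof[Proof of theorem~\ref{thm-concan} for thin $M$] Suppose inductively that $BC_T$ is $n$-analytic to order $k\ge0$ for all thin $m$-manifolds $T$. By lemmas~\ref{lem-low}, \ref{lem-compare} and~\ref{lem-hur}(i), so is $(Y_1,W)$ for every $\xi$ and $W$. Suppose that the estimate of order $k+1$ fails at $V$. Let $\nu$ be the least integer such that $\pi_\nu R_{k+1}BC_{T_0}(V)\ne0$ for some thin $m$-manifold $T_0$. Then $2\le\nu<b_{k+1}(V)$, by lemma~\ref{lem-hur}(i). Write
\[ A(U)=\pi_{\nu-1}R_{k+1}G_U(V), \]
so that $A(\hat T_0)\ne0$. Take $X=T_0$ and $\xi=\RR\oplus TT_0$.

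By lemma~\ref{lem-compare}, each $R_{k+1}(Y_1,W)(V)$ is $\nu$-connective with $\pi_\nu\cong A(W^\circ)$. By lemma~\ref{lem-hur}(ii), the spectrum $R_{k+1}\Sigma^\infty_+Y_p(V)$ is therefore $\nu$-connective. Its $\pi_\nu$ is
\[ a_p=H_0\big(Y_p(0);\,A(W_1^\circ)\oplus\dots\oplus A(W_p^\circ)\big), \]
with local coefficients. These spectra form a semi-simplicial spectrum, which is trivial in degree $p=0$ because $Y_0$ is constant. Its realization is $R_{k+1}\Sigma^\infty_+|Y_\bullet|(V)$, which is trivial by lemma~\ref{lem-low}. In the spectral sequence of the skeleton filtration, $E^2_{1,\nu}$ can neither support nor receive a differential. So it is zero, which means that
\begin{equation}\label{eqn-onto}
d_0-d_1+d_2\co a_2\lra a_1\quad\text{is onto.}
\end{equation}

We contradict this by constructing a nonzero homomorphism on the cokernel. Let $e\co T\to\partial W^\circ$ be any embedding of a thin $m$-manifold. The tangential structure of $W$ gives a bundle map $\RR\oplus TT\to\RR\oplus TT_0$. Since $T$ is thin, this comes from a unique homotopy class of bundle maps $TT\to TT_0$. By immersion theory and general position, that in turn comes from a unique isotopy class of embeddings $j_e\co T\to\intr(T_0)$. We claim that there is a unique homomorphism
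\[ \varepsilon_W\co A(W^\circ)\lra A(\hat T_0)\quad\text{with}\quad\varepsilon_W\circ e_*=(j_e)_*\ \text{ for all }e. \]
Indeed, choose a face $f\co T_1\to\partial W^\circ$. By lemma~\ref{lem-compare} we can and must put $\varepsilon_W=(j_f)_*f_*^{-1}$. The map $f$ is $(d-6)$-connected. So by general position any $e$ is isotopic to $f\circ\iota$ for an embedding $\iota\co T\to\intr(T_1)$. Then $j_e$ is isotopic to $j_f\circ\iota$, which proves the claim.

By uniqueness, the $\varepsilon_W$ are compatible with paths in $Y_1(0)$ and with the inclusions $W_j^\circ\subset(W_1\cup W_2)^\circ$. So they define a homomorphism $a_1\to A(\hat T_0)$ which kills the image of $d_0-d_1+d_2$. It is onto: take $W=T_0\times[0,1]$, as a morphism $\emptyset\to\emptyset$, with $e$ the inclusion of an end. By~(\ref{eqn-onto}) we get $A(\hat T_0)=0$, a contradiction. \qed

\proof[Proof of theorem~\ref{thm-concan} in general] Suppose that $h(M)\le q$ where $q\ge4$, and that the theorem holds for $m$-manifolds with handles of index $\le q-1$. Let $D_1,D_2,\dots$ be disjoint parallel copies of the union of the cocores of the $q$-handles. For a finite nonempty set $J$ of indices, let $M_J$ be obtained by drilling $D_J=\bigcup_{j\in J}D_j$. By lemma~\ref{lem-drill}(b), $h(M_J)\le q-1$.

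The homotopy fiber of $BC_{M_J}(V)\to BC_M(V)$ is $CE(D_J\times D(V),M\times D(V))$, which is connected. By theorem~\ref{thm-disj}(ii) and the dual Blakers--Massey theorem \cite[2.6]{Calc2}, the cube formed by these fibers for $J\subset\{1,\dots,r\}$ is at least $r$-cocartesian. Letting $r$ tend to infinity gives
\[ \hocolim_{J\ne\emptyset}BC_{M_J}\simeq BC_M. \]
Corollary~\ref{cor-stab}(ii) and Igusa's theorem complete the induction. \qed

\section{From concordances to homeomorphisms}
For an inner product space $U$ let $\HH_U=U\times[0,\infty)$, so that $\sigma_V\HH_U=\HH_{U\oplus V}$. Let $\mathsf D(U)$ and $\mathsf H(U)$ be the groups of diffeomorphisms and homeomorphisms of $\HH_U$, with the weak topologies. Let $\mathsf D_c(U)$ and $\mathsf H_c(U)$ be their compactly supported versions. Write the last coordinate as $r^2$. Then $\sigma_V\varphi$ acts as $\varphi$ on the product of $U$ with each ray of the half-space $\{(v,r):r\ge0\}$. This also makes sense for homeomorphisms, so all four groups are functors of $U$.

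We have $\mathsf D_c(\RR^m\oplus V)=C_{D^m}(V)$, and $\mathsf H_c(U)$ is contractible by the Alexander trick. The maps $O(U)\to\mathsf D(U)$ and $\TOP(U)\to\mathsf H(U)$, given by product with the identity, are natural in $U$. They are weak equivalences: in the smooth case by linearization, and in the topological case by pushing out a collar. So $\hofib(\mathsf D\to\mathsf H)\simeq\Omega F$ as functors, where $F(U)=\TOP(U)/O(U)$.

\begin{prop}\label{prop-smooth}
For $m\ge5$ and $k\ge0$ we have $C_{D^m}^{(k)}(0)\simeq\Omega^{m+1}F^{(k+1)}(\RR^m)$.
\end{prop}

\proof Let $\mathbb S$ be the functor $U\mapsto S^U$, and let $\Gamma$ be right adjoint to the objectwise smash product with $\mathbb S$. In the notation of appendix~\ref{sec-an} there is an isomorphism
\[ \mathbb S\wedge\sJ_k(U,-)\cong S^U\wedge\sJ_{k+1}(U,-), \]
because the target of an isometry $f$ on $U$ splits as $U\oplus\textup{coker}f$. Hence for any based functor $K$,
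\begin{equation}\label{eqn-gamma}
(\Gamma K)^{(k)}(U)\cong\Omega^UK^{(k+1)}(U).
\end{equation}

Conjugation by translations of $U$ gives compatible natural transformations $\mathbb S\wedge\mathsf D_c\to\mathsf D$ and $\mathbb S\wedge\mathsf H_c\to\mathsf H$. Their adjoints induce a natural transformation
\begin{equation}\label{eqn-scan}
\mathsf D_c\simeq\hofib(\mathsf D_c\to\mathsf H_c)\lra\hofib(\Gamma\mathsf D\to\Gamma\mathsf H)\simeq\Gamma\Omega F.
\end{equation}
We identify it at a fixed $U$. By~(\ref{eqn-gamma}), $\Gamma\mathsf H(U)=\Omega^U\hofib(\mathsf H(U)\to\mathsf H(U\oplus\RR))$. Restriction to the boundary is an equivalence $\mathsf H(U\oplus\RR)\to\TOP(U\oplus\RR)$, and it takes $\sigma_\RR\varphi$ to the double of $\varphi$. So $\Gamma\mathsf H(U)$ is equivalent to the space of maps of pairs
\[ (\HH_U,\partial\HH_U)\lra(\TOP(U\oplus\RR),\mathsf H(U)) \]
which tend to the identity at infinity. The image of $\varphi\in\mathsf H_c(U)$ takes $y\in\HH_U$ to the conjugate of the double of $\varphi$ by translation through $y$. This conjugate represents the germ of $\varphi$ at $y$. In other words, $\mathsf H_c(U)\to\Gamma\mathsf H(U)$ takes $\varphi$ to the induced automorphism of the tangent microbundles of $(\HH_U,\partial\HH_U)$. Likewise $\mathsf D_c(U)\to\Gamma\mathsf D(U)$ is the derivative.

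Parametrized smoothing theory \cite{BL1,BL2}, \cite[Essay~V]{KS} says that, for a manifold with boundary of dimension $\ge6$, the square formed by diffeomorphisms, homeomorphisms and these two spaces of tangential automorphisms is homotopy cartesian. So~(\ref{eqn-scan}) is a weak equivalence for $|U|\ge5$. Now apply~(\ref{eqn-gamma}). \qed

\proof[Proof of theorem~\ref{thm-top}] We show by induction on $k$ that
\begin{equation}\label{eqn-est}
F^{(k+1)}(\RR^m)\text{ is $(m+k(m-8)+1)$-connective for all }m\ge10.
\end{equation}
By \cite[Essay~V, \S5]{KS} and Cerf's theorem \cite{Cerf}, $F^{(1)}(\RR^m)$ is even $(m+2)$-connective. Let $k\ge1$. By theorem~\ref{thm-concan} and proposition~\ref{prop-smooth}, $\pi_iF^{(k+1)}(\RR^m)=0$ for $m+1\le i\le m+k(m-8)$. For $i\le m$ we use the fibration sequence~(\ref{eqn-fib}). It suffices that $\pi_iF^{(k)}(\RR^m)=0$ for $i\le m$ and $\pi_iF^{(k)}(\RR^{m+1})=0$ for $i\le m+1+k$. For $k=1$ this was just noted. For $k\ge2$ it holds by induction, since $(k-1)(m-7)\ge k$. This proves~(\ref{eqn-est}).

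By example~\ref{expl-O}, the $(k+1)$-th derivative of $BO(-)$ at $\RR^m$ is $(m+k(m-1))$-connective. The fibration sequence $F\to BO(-)\to Bt$ now gives $\pi_iBt^{(k+1)}(\RR^m)=0$ for $1\le i<m+k(m-8)$. The case $i=0$ follows from~(\ref{eqn-fib}) by induction on $k$. Lemma~\ref{lem-rem}, applied to $Bt(\RR^{10}\oplus-)$, gives the same connectivity for $R_{k+1}Bt(\RR^m)$, and the bound on $\Theta^{(k+1)}Bt$ follows as well. In particular the layers at $\RR^m$ are connected, and so is $T_kBt(\RR^m)$. Hence the map to it is $(m+k(m-8))$-connected. The same argument applies to $F$. \qed

\appendix
\section{Analytic functors and stabilization}\label{sec-an}
We use the following facts from \cite{WeissOrth}. They also hold for spectrum-valued functors, by applying them to the terms of $\Omega$-spectra. All constructions are compatible with replacing $F$ by $F(\RR^m\oplus-)$.

Let $\sJ_k(V,V')$ be the Thom space of the bundle with fiber $\RR^k\otimes\textup{coker}f$ over the space of isometries $f\co V\to V'$. Put $F^{(k)}(V)=\nat(\sJ_k(V,-),F)$. Then $F^{(0)}=F$, and there are fibration sequences
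\begin{equation}\label{eqn-fib}
F^{(k+1)}(V)\lra F^{(k)}(V)\lra\Omega^kF^{(k)}(V\oplus\RR).
\end{equation}
The maps on the right are the structure maps of $\Theta^{(k)}F$. The functor $F^{(k+1)}$ is also the homotopy fiber of $F\to\tau_kF$, where $\tau_kF(V)=\holim_{0\ne U\subset\RR^{k+1}}F(U\oplus V)$. One calls $F$ polynomial of degree $\le k$ if $F\simeq\tau_kF$. The map $F\to T_kF=\hocolim_i\tau_k^iF$ is homotopy initial among maps to such functors, and induces equivalences on $\Theta^{(j)}$ for $j\le k$.

It follows that $F\mapsto F^{(k)}$ commutes with homotopy limits, and that $R_k$ preserves fibration sequences. For spectrum-valued functors, both commute with homotopy colimits.

The functor $V\mapsto\Sigma^\infty S^{kV}$ is polynomial of degree $\le k$. Put $D_k(V)=(S^{kV}\wedge\Theta^{(k)}F)_{hO(k)}$. If $F$ is space-valued and $T_0F\simeq*$, then $T_kF$ is the homotopy fiber of a natural map $T_{k-1}F\to\Omega^\infty\Sigma D_k$.

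\begin{lem}\label{lem-rem}
Let $k\ge1$ and $b\in\mathbb Z$. Consider the condition on a functor that its value at every $V$ be $(k|V|+b)$-connective. It holds for $R_kF$ if and only if it holds for $F^{(k)}$, and then $\Theta^{(k)}F$ is $b$-connective. If it holds for $F$, then it holds for both.
\end{lem}

\proof If $G^{(j)}$ satisfies the condition and $j<k$, then so does $G^{(j+1)}$, by~(\ref{eqn-fib}). Apply this to $G=F$ and to $G=R_kF$; in both cases $G^{(k)}\simeq F^{(k)}$.

Conversely let $G=R_kF$, and suppose that $G^{(j+1)}$ satisfies the condition, where $j<k$. By~(\ref{eqn-fib}), the maps in the sequence
\[ G^{(j)}(V)\to\Omega^jG^{(j)}(V\oplus\RR)\to\Omega^{2j}G^{(j)}(V\oplus\RR^2)\to\cdots \]
have $(k|V|+b)$-connective fibers. The colimit is contractible, because $T_{k-1}G\simeq*$. So $G^{(j)}$ satisfies the condition. \qed

\begin{lem}\label{lem-hur}
Let $Y$ be a functor to unbased spaces such that all maps $Y(V)\to Y(V\oplus\RR)$ are $2$-connected. Suppose that $(Y,y)$ is $n$-analytic to order $k\ge0$ for every $y\in Y(0)$.
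\begin{itemize}
\item[(i)] The spaces $R_{k+1}(Y,y)(V)$ are simply connected.
\item[(ii)] Fix $V$ and $\nu<b_{k+1}(V)$. Suppose that $R_{k+1}(Y,y)(V)$ is $\nu$-connective for all $y$, with $\pi_\nu=A_y$. Then $R_{k+1}\Sigma^\infty_+Y(V)$ is $\nu$-connective, and its $\pi_\nu$ is naturally isomorphic to $H_0(Y(0);A)$.
\end{itemize}
\end{lem}

\proof For $k=0$, (i) holds by hypothesis. For $k\ge1$, $R_{k+1}$ is the fiber of the map from $R_k$ to the $k$-th layer. Both are $b_k(V)$-connective, and $b_k(V)\ge3$.

For (ii), note that $Y$ is the homotopy colimit over $Y(\RR^\infty)$ of the fibers of $Y\to T_0Y$. These fibers are the functors $R_1(Y,y)$, and $Y(0)\to Y(\RR^\infty)$ is $2$-connected. So it suffices to treat a based functor $F$ with simply connected values and $T_0F\simeq*$.

Let $Z$ be the fiber of $\Sigma^\infty F\to\Sigma^\infty T_kF$. By the relative Hurewicz theorem, $Z(V)$ is $\nu$-connective with the same $\pi_\nu$ as $R_{k+1}F(V)$. Since $\Omega^\infty$ preserves polynomial functors, the universal property of $T_k$ gives $T_kZ\simeq*$. So there is a fibration sequence
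\[ Z\lra R_{k+1}\Sigma^\infty F\lra R_{k+1}\Sigma^\infty T_kF. \]
Call a spectrum-valued functor \emph{negligible} if its value at every $V$ is $(b_{k+1}(V)+1)$-connective. It remains to show that the last term is negligible. This is clear for $k=0$, so let $k\ge1$.

A \emph{block} of degree $j\ge1$ is a functor built by homotopy colimits from $V\mapsto\Sigma^{jn+1}\Sigma^\infty S^{jV}$. It is polynomial of degree $\le j$ and $b_j(V)$-connective. The smash product of blocks of degrees $j$ and $j'$ is the suspension of a block of degree $j+j'$, and so it is negligible if $j+j'>k$. Let $\sB$ be the class of finite extensions of negligible functors and blocks of degree $\le k$. Then $\sB$ is closed under smash products, and a smash product of more than $k$ of its members is negligible. By lemma~\ref{lem-rem}, $R_{k+1}$ takes members of $\sB$ to negligible functors. We show that $\Sigma^\infty T_jF\in\sB$ for $j\le k$, by induction on $j$.

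By hypothesis $D_j$ is a block of degree $j$. The functor $L=\Sigma^{-1}\Sigma^\infty\Omega^\infty\Sigma D_j$ is the limit of the Goodwillie tower with layers $\Sigma^{-1}(\Sigma D_j)^{\wedge s}_{h\Sigma_s}$, $s\ge1$ \cite{AK}. These layers lie in $\sB$ and are negligible for $s>k$. So $L\in\sB$. Now use the Eilenberg--Moore tower of $T_jF\to T_{j-1}F\to\Omega^\infty\Sigma D_j$, which converges because the base is simply connected \cite{Bous}. It has limit $\Sigma^\infty T_jF$, and its layers are $\Sigma^\infty T_{j-1}F$ and $(T_{j-1}F)_+\wedge L^{\wedge s}$ for $s\ge1$. Again these lie in $\sB$ and are negligible for $s>k$. \qed

\begin{cor}\label{cor-stab}
\textup{(i)} A based functor $F$ with simply connected values and $T_0F\simeq*$ is $n$-analytic if and only if $\Sigma^\infty F$ is.

\textup{(ii)} Let $Y\simeq\hocolim_\alpha Y_\alpha$, where $Y$ and the $Y_\alpha$ are based functors with connected values which take all maps $V\to V\oplus\RR$ to $2$-connected maps. If the $Y_\alpha$ are $n$-analytic, then so is $Y$.
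\end{cor}

\proof Part (i) follows from lemma~\ref{lem-hur} by induction on $k$ and $\nu$. In (ii), $R_1Y$ is the homotopy colimit of the fibers of $Y_\alpha\to T_0Y$. Each of these is a homotopy colimit, over the fiber of $T_0Y_\alpha\to T_0Y$, of functors equivalent to $R_1Y_\alpha$. So $\Sigma^\infty_+R_1Y$ is $n$-analytic by (i), and then so is $R_1Y$. \qed

\begin{expl}\label{expl-O}{\rm
Let $a\ge3$. Suppose that $F(V)$ is $(a+|V|)$-connective and that $\Sigma^\infty F$ is polynomial of degree $\le1$. Then $F$ is $(a-1)$-analytic, by lemma~\ref{lem-rem} and corollary~\ref{cor-stab}(i). This applies to $S^a\wedge S^V$. The maps $BO(\RR^{a+i}\oplus V)\to BO(\RR^{a+i+1}\oplus V)$ have fibers $S^{a+i}\wedge S^V$, and their colimit has trivial derivatives. So $BO(\RR^a\oplus-)$ is $(a-1)$-analytic. Hence the $k$-th derivative of $GL(\RR^a\oplus-)$ at $V$ is $k(a-1+|V|)$-connective.}
\end{expl}

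\section{Embeddings in a thickened boundary}\label{sec-emb}
Let $W$ be a thin manifold of dimension $d\ge11$, and let $P\subset\partial W$ be a thin codimension zero submanifold. Put $N_V=\partial\sigma_VW$, so that $P\subset N_0\subset N_V$. Let $I(V)$ be the space of bundle maps $TP\oplus V\to TN_V$. Let $E(V)\subset I(V)$ consist of those which extend the derivative of an embedding $P\to N_V$. Both are functors of $V$, based at the inclusion.

\begin{prop}\label{prop-emb}
There is a fibration sequence of functors $G_{W\smin P}\to G_W\to E$. The map $E(0)\to E(\RR)$ is $2$-connected, and $E$ is $(d-9)$-analytic.
\end{prop}

\proof Restrict the derivative of $\varphi\in G_W(V)$ to $TN_V|P=TP\oplus V$, and divide by $u$ on the summand $V$. By~(\ref{eqn-thick}) this is a natural map to $E(V)$. We have $\sigma_V(W\smin P)=\sigma_VW\smin P$. So the homotopy fiber is $G_{W\smin P}(V)$, by isotopy extension and uniqueness of tubular neighborhoods.

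The projection $N_V\to W$ is $(d-4+|V|)$-connected, by~(\ref{eqn-wall}). Since $P$ is thin, it follows that $I(0)\to I(\RR)$ is $3$-connected. By immersion theory and general position $E(V)\to I(V)$ is $3$-connected too. This gives the second claim.

Let $S\subset N_0$ be finite, and let a tilde denote pullback along the based path fibration over $W$. The cofiber of $\tilde N_V\to\tilde W\simeq*$ is naturally $(\tilde W/\tilde N_0)\wedge S^V$. The cofiber of $\tilde N_V\smin\tilde S\to\tilde N_V$ is naturally $\tilde S_+\wedge S^{d-1}\wedge S^V$. So example~\ref{expl-O} applies to the homotopy fiber of $N_V\smin S\to W$, with $a=d-4$. Hence $N_V\smin S$ is $(d-5)$-analytic. By the usual fibrations, so are the ordered configuration spaces of $N_V$ and the frame bundle of $N_V$. As $I(V)$ is a space of sections over a $3$-complex with values in that frame bundle, $I$ is $(d-9)$-analytic.

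The homotopy fiber of $E\to I$ is the space $K(P)$ of embeddings modulo immersions of $P$ in $N_V$. We apply manifold calculus to $O\mapsto K(O)$, for open $O\subset\intr(P)$. The tower is natural in $V$, and it converges because $P$ is thin \cite{WeissEmb,GW}. Its first stage is contractible. For $r\ge2$, its $r$-th layer $L_r$ is a space of sections over a relative complex of dimension $\le3r$. The fibers are the total homotopy fibers of the cubes $S'\mapsto K(S')$, where $S'\subset S$ and $|S|=r$. Here $K(S')$ is the homotopy fiber of $\emb(S',N_V)\to N_V^{S'}$. Fix $k\ge1$. We estimate $L_r^{(k)}$ in two ways.

First, the cube of configuration spaces is $((r-1)(d-3+|V|)+1)$-cartesian, by \cite[2.3]{Calc2}. So $L_r(V)$ is $((r-1)(d-6+|V|)-2)$-connective. For $r>k$ this number is at least $k(d-9+|V|)+1$, and it tends to infinity with $r$. By lemma~\ref{lem-rem}, the fiber of the map from $K(P)$ to the $k$-th stage has a $k$-th derivative of the required connectivity.

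Second, let $2\le r\le k$. We count as in \cite[appendix~E]{RWdisc}. The space $K(S')^{(k)}(V)$ is $k(d-5+|V|)$-connective, and it is contractible if $|S'|\le1$. Passing to the total homotopy fiber lowers the connectivity by at most $r-2$, and passing to sections by at most $3r$. So $L_r^{(k)}(V)$ is $(k(d-9+|V|)+2)$-connective. Therefore $K(P)$ is $(d-9)$-analytic, and so is $E$. \qed

\end{document}
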